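\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cE{\mathcal{E}}
\def\Var{\operatorname{Var}}
\def\Ent{\operatorname{Ent}}
\def\gap{\operatorname{gap}}
\def\1{\mathbf{1}}
\def\d{\mathrm{d}}
\def\deq{\triangleq}
\def\ave#1{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\title{\bf An Efron--Stein Inequality for Ising Ferromagnets\\
and the Optimal Relaxation Time of the Wolff Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The variance of a function of independent spins is at most the sum of the variances produced by resampling one spin at a time. For interacting spins at low temperature, this can fail by an exponential factor. We prove that it holds again, with a universal constant, for every zero-field Ising ferromagnet once each spin is replaced by its Fortuin--Kasteleyn cluster. No condition is placed on the graph or on the size of the couplings. Consequently, the Wolff single-cluster algorithm has relaxation time $O(n)$ on every $n$-vertex graph at every temperature, and this order is optimal. The proof explores one cluster in continuous time and compares the third moment of a martingale with positive jumps to that of a symmetric random variable. We deduce strong data processing inequalities for power divergences, and give applications to external fields and to $O(N)$ models.
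\end{abstract}

\tableofcontents

\section{Introduction}

The Efron--Stein--Steele inequality \cite{ES81,Steele} says that a function of independent random variables $\sigma_1,\ldots,\sigma_n$ satisfies
\begin{align}\label{eq:ESS}
\Var[f(\sigma)]\le\sum_{u=1}^n\E\big[\Var[f(\sigma)\,|\,\sigma_v,\ v\ne u]\big].
\end{align}
Equivalently, the channel that erases one randomly chosen coordinate contracts the $\chi^2$-divergence from the product law by the factor $1-1/n$. This is a basic example of a \emph{strong data processing inequality} (SDPI). For the Ising model at low temperature, \eqref{eq:ESS} can fail by a factor exponential in $n$, and single-site dynamics is correspondingly slow.

The standard remedy is to flip whole clusters of aligned spins. The Swendsen--Wang algorithm \cite{SW} updates all clusters at once. The Wolff algorithm \cite{Wolff} chooses a random vertex $u$, grows only its cluster $C_u$, and flips it. Raginsky \cite{Raginsky}, in his study of SDPIs for discrete channels, bounded the SDPI constants of the Swendsen--Wang chain in terms of those of the heat-bath chain, building on a comparison due to Ullrich \cite{Ullrich}. Such comparisons are informative when the heat-bath chain is fast. Cluster algorithms, however, are used mainly when it is slow.

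Bounds valid at all temperatures begin with Jerrum and Sinclair \cite{JS}. Guo and Jerrum \cite{GJ} adapted their canonical paths to prove polynomial mixing of the random-cluster and Swendsen--Wang dynamics on every graph. Feng, Guo and Zhang \cite{FGZ} recently showed that the single-edge random-cluster dynamics on a graph with $m$ edges mixes in $O(nm\log m)$ steps. Direct comparison of Dirichlet forms transfers these results to the Wolff chain, but the resulting relaxation time bounds are at least quadratic in $n$. Chen et al.\ \cite{CJMYZ} obtained optimal bounds for Swendsen--Wang on bounded-degree graphs in a nonzero field. For the Wolff chain itself, Cui and Gong \cite{CG} proved a log-Sobolev inequality in one dimension.

Our main result (Theorem~\ref{thm:main}) is that every zero-field Ising ferromagnet satisfies
\begin{align}\label{eq:intro}
\Var[f(\sigma)]\le\kappa\sum_{u=1}^n\E\big[\Var[f(\sigma)\,|\,C_u,\ (\sigma_v)_{v\notin C_u}]\big]
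\end{align}
with a universal constant $\kappa$. It follows that the Wolff chain has spectral gap at least $1/(\kappa n)$ (Theorem~\ref{thm:gap}). With time counted in cluster updates, no choice of graph or temperature makes its relaxation slower, beyond a constant factor, than it is for independent spins.

The proof does not use canonical paths. We decompose the variance along an exploration of one cluster, in the spirit of the martingale method \cite{LY} and of localization schemes \cite{CE}. Exploration martingales for percolation clusters go back to Aizenman, Kesten and Newman \cite{AKN}. A linear differential equation, analogous to the linearized transport flows of \cite{KM,MS}, then expresses the variance through flips of that cluster. Its solution could \emph{a priori} be exponentially large. The key step is a third-moment identity that controls its size.

Section~\ref{sec:background} describes the model and the exploration. Section~\ref{sec:main} proves \eqref{eq:intro}. Its consequences for spectral gaps and SDPI constants are derived in Section~\ref{sec:SDPI}, and Section~\ref{sec:apps} gives applications. Section~\ref{sec:summary} reviews the results and states what remains open. Two elementary estimates are deferred to the Appendix.

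\subsection{Notation}

Throughout, $V$ is a set of $n$ vertices, and each unordered pair $xy$ of distinct vertices carries a coupling $J_{xy}\in[0,\infty)$. Pairs with $J_{xy}>0$ are called edges. For $\sigma\in\{-1,1\}^V$ and $A\subseteq V$, the configuration $\sigma^A$ is obtained by reversing the spins in $A$. We write $\|U\|_p=(\E|U|^p)^{1/p}$ and $x^\pm=\max\{\pm x,0\}$.

For convex $\Phi$, let $\Ent_\Phi[U]=\E[\Phi(U)]-\Phi(\E U)$. If $X\sim\mu$ and $Y$ is the output of a channel $K$ with input $X$, the SDPI constant is \cite{Raginsky}
\begin{align}\label{eq:eta}
\eta_\Phi(\mu,K)=\sup_{\nu\neq\mu}\frac{D_\Phi(\nu K\|\mu K)}{D_\Phi(\nu\|\mu)}
=1-\inf_f\frac{\E\big[\Ent_\Phi[f(X)|Y]\big]}{\Ent_\Phi[f(X)]},
\end{align}
where $f$ ranges over nonconstant probability densities with respect to $\mu$.

\section{Background on clusters and their exploration}\label{sec:background}

The zero-field ferromagnetic Ising measure is
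$\mu(\sigma)\propto\exp\big(\sum_{xy}J_{xy}\sigma_x\sigma_y\big)$.
Given $\sigma\sim\mu$, declare each edge $xy$ \emph{open} independently with probability $1-e^{-J_{xy}(1+\sigma_x\sigma_y)}$. Let $\omega$ be the set of open edges, and let $C_u$ be the vertex set of the component of $u$ in $(V,\omega)$. The law of $(\sigma,\omega)$ is the Edwards--Sokal coupling \cite{EdS}. The following property is standard.

\begin{proposition}\label{prop:markov}
Conditionally on $C_u=A$, the spin $\sigma_u$ is uniform and independent of the restriction of $(\sigma,\omega)$ to $V\setminus A$. That restriction has the Edwards--Sokal law for the couplings within $V\setminus A$.
\end{proposition}
\begin{proof}
The probability of $(\sigma,\omega)$ is proportional to $\prod_{xy\in\omega}(e^{2J_{xy}}-1)\1\{\sigma_x=\sigma_y\}$. On $\{C_u=A\}$ no open edge leaves $A$, so this weight factors over $A$ and $V\setminus A$. The first factor is invariant under reversal of the spins in $A$.
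\end{proof}

\subsection{Exploring a cluster in continuous time}\label{ssec:explore}

Fix $u$ and an ordering of the edges, and condition on $\sigma_u=1$. Let $(\zeta_{xy})$ be independent exponential variables of mean one, independent of $\sigma$. We realize $\omega$ by opening $xy$ when $\zeta_{xy}\le J_{xy}(1+\sigma_x\sigma_y)$.

Start from $C(0)=\{u\}$. Take the first untested edge $xy$ with $x$ in the current set and $y$ outside it. Test this edge for $\min\{J_{xy},\zeta_{xy}/(1+\sigma_y)\}$ units of time, and add $y$ to the set at the end of the test if the edge is open. Repeat until no such edge remains. The process ends at a time $T\le\sum J_{xy}$, and $C(T)=C_u$.

Let $y_t$ be the outer endpoint under test at time $t$, taken left-continuous, and let $N_t=|C(t)|-1$. Let $(\cF_t)$ be the filtration generated by the exploration, and let $\cG_t$ be generated by $\cF_t$ and $\sigma$. The words ``predictable'' and ``stopping time'' refer to $(\cF_t)$. All processes are stopped at $T$, and integrals without limits run over $(0,T]$.

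Write $\ave{F}_t=\E[F(\sigma)|\cF_t]$, and let $\ave{F;G}_t$ denote the conditional covariance. Put $m_t=\ave{\sigma_{y_t}}_{t-}$. By construction, $N$ has intensity $1+\sigma_{y_t}$ with respect to $(\cG_t)$, and hence intensity $1+m_t$ with respect to $(\cF_t)$. Thus
\[
\d\widehat N_t\deq\d N_t-(1+\sigma_{y_t})\,\d t,
\qquad
\d\widetilde N_t\deq\d N_t-(1+m_t)\,\d t
\]
define a $\cG$-martingale and an $\cF$-martingale, respectively. They are related by
\begin{align}\label{eq:two}
\d\widetilde N_t-\d\widehat N_t=(\sigma_{y_t}-m_t)\,\d t .
\end{align}

\begin{proposition}\label{prop:filter}
The exploration has the following properties.
\begin{enumerate}
\item For all $v,w\in V$, we have $\ave{\sigma_v}_t\ge0$ and $\ave{\sigma_v;\sigma_w}_t\ge0$.
\item Given $\cF_T$, the spins outside $C_u$ follow the zero-field Ising measure on $V\setminus C_u$. In particular, reversing all of them preserves the conditional law.
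\item For every function $F$ of $\sigma$,
\begin{align}\label{eq:filter}
\d\ave{F}_t=\frac{\ave{F;\sigma_{y_t}}_{t-}}{1+m_t}\,\d\widetilde N_t .
\end{align}
\end{enumerate}
\end{proposition}
\begin{proof}
Given $\sigma$, the likelihood of the exploration up to time $t$ is
\[
\prod_{v\in C(t)\setminus\{u\}}(1+\sigma_v)\,\exp\Big(-\int_0^t(1+\sigma_{y_s})\,\d s\Big).
\]
By Bayes' rule, the spins on $C(t)$ equal $1$, and the others follow the Ising measure on $V\setminus C(t)$ with external field
\[
h_t(v)=\sum_{x\in C(t)}J_{xv}-\int_0^t\1\{y_s=v\}\,\d s\ \ge\ 0 .
\]
The Griffiths--Kelly--Sherman inequalities \cite{Griffiths,KS} state that spins of a ferromagnet in a nonnegative field have nonnegative means and covariances. This gives Part~1. At time $T$, every edge leaving $C_u$ has been tested for its full duration, so $h_T=0$ outside $C_u$. This gives Part~2.

Between jumps, the likelihood formula gives $\frac{\d}{\d t}\ave{F}_t=-\ave{F;\sigma_{y_t}}_t$. At a jump, $\ave{F}_{t-}$ is replaced by $\ave{F\,(1+\sigma_{y_t})}_{t-}/(1+m_t)$. Together these are \eqref{eq:filter}, the usual filtering equation for a counting process \cite{Bremaud}.
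\end{proof}

\section{An Efron--Stein inequality for clusters}\label{sec:main}

For $f:\{-1,1\}^V\to\mathbb R$, define
\[
\delta_uf\deq\tfrac12\big(f(\sigma)-f(\sigma^{C_u})\big).
\]
By Proposition~\ref{prop:markov}, $(\delta_uf)^2$ is the conditional variance in \eqref{eq:intro}. We set $\kappa=2\cdot10^7$; this value has not been optimized.

\begin{theorem}\label{thm:main}
For every finite $V$, all nonnegative couplings, and every $f$,
\[
\Var[f(\sigma)]\le\kappa\sum_{u\in V}\E\big[(\delta_uf)^2\big].
\]
\end{theorem}

We derive this from a bound on the variance revealed by a single cluster.

\begin{theorem}\label{thm:one}
In the same setting, for every $u\in V$,
\[
\Var\big[\E[f(\sigma)|C_u,\sigma_u]\big]\le\kappa\,\E\big[|C_u|\,(\delta_uf)^2\big].
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $|V|$; the case $V=\varnothing$ is trivial. Fix $u$. By Proposition~\ref{prop:markov} and the induction hypothesis on $V\setminus C_u$,
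\[
\E\big[\Var[f(\sigma)|C_u,\sigma_u]\big]\le\kappa\,\E\sum_{v\notin C_u}(\delta_vf)^2 .
\]
Since $\delta_vf=\delta_uf$ for $v\in C_u$, Theorem~\ref{thm:one} gives
\[
\Var\big[\E[f(\sigma)|C_u,\sigma_u]\big]\le\kappa\,\E\sum_{v\in C_u}(\delta_vf)^2 .
\]
Add these inequalities and use the law of total variance.
\end{proof}

It remains to prove Theorem~\ref{thm:one}. The next three lemmas use the setting of Section~\ref{ssec:explore}, so expectations are conditional on $\sigma_u=1$.

\subsection{A correction with positive jumps}

Call a bounded, nonnegative, predictable process $b=(b_t)$ a \emph{source}, and set
\[
R\deq\int b_t(\sigma_{y_t}-m_t)\,\d t,\qquad
S\deq\Big(\int b_t^2\,\d t\Big)^{1/2}.
\]
We will split $R$ into a term with conditional mean zero given $\sigma$ and a term that changes sign when the spins outside $C_u$ are reversed. Along each exploration path, define $a_t\in\mathbb R^V$ and $\psi_t$ by
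\begin{align}\label{eq:ode}
a_0=0,\qquad
\frac{\d a_t}{\d t}=(b_t+\psi_t)\,\mathbf e_{y_t},\qquad
\psi_t=\frac{\sum_v a_t(v)\ave{\sigma_v;\sigma_{y_t}}_{t-}}{1+m_t},
\end{align}
where $\mathbf e_v$ is the $v$th coordinate vector. This is a linear equation, and its coefficients lie in $[0,1]$ by Proposition~\ref{prop:filter}. It therefore has a unique solution, $\psi$ is predictable and linear in $b$, and Gr\"onwall's inequality gives
\begin{align}\label{eq:gronwall}
0\le\psi_t\le e^{T}\int b_s\,\d s .
\end{align}
Define
\[
M_t\deq\int_0^t\psi_s\,\d\widehat N_s,\qquad
[M]_t=\int_0^t\psi_s^2\,\d N_s,\qquad
\Lambda\deq\Big(\int\psi_t^3\,\d N_t\Big)^{1/3}.
\]
All these quantities are bounded. Both $M$ and $M^2-[M]$ are $\cG$-martingales starting at zero.

\begin{lemma}\label{lm:split}
For every source,
\[
B\deq R-M_T=\sum_{v\notin C_u}a_T(v)\,\sigma_v .
\]
In particular, the conditional law of $B$ given $\cF_T$ is symmetric about zero.
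\end{lemma}
\begin{proof}
Let $B_t=\sum_va_t(v)(\sigma_v-\ave{\sigma_v}_t)$. By \eqref{eq:filter}, \eqref{eq:ode} and \eqref{eq:two},
\[
\d B_t=(b_t+\psi_t)(\sigma_{y_t}-m_t)\,\d t-\psi_t\,\d\widetilde N_t
=b_t(\sigma_{y_t}-m_t)\,\d t-\psi_t\,\d\widehat N_t .
\]
Hence $B_T=R-M_T$. At time $T$, we have $\sigma_v=\ave{\sigma_v}_T=1$ on $C_u$ and $\ave{\sigma_v}_T=0$ outside $C_u$. This proves the formula. Symmetry follows from Part~2 of Proposition~\ref{prop:filter}, since $a_T$ is $\cF_T$-measurable.
\end{proof}

\subsection{A bound via third moments}

If $M_T$ were much larger than $R$, Lemma~\ref{lm:split} would make it nearly symmetric. But all jumps of $M$ are positive, which makes it skewed. The next lemma quantifies this conflict. Its bound covers the whole exploration, although it depends only on the number of jumps made before the source stops.

\begin{lemma}\label{lm:third}
Suppose that the source vanishes after a stopping time $\tau\le T$, and that $N_\tau\le L$ for a constant $L\ge1$. Then
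\[
\|\Lambda\|_3\le8L^{1/3}\|R\|_3 .
\]
\end{lemma}
\begin{proof}
At a jump of size $\psi_t$, the process $M^3-3M[M]$ changes by $3(M_{t-}^2-[M]_{t-})\psi_t-2\psi_t^3$. Between jumps, its differential is $3(M^2-[M])\,\d M$. Therefore
\[
M_T^3-3M_T[M]_T+2\Lambda^3=3\int\big(M_{t-}^2-[M]_{t-}\big)\,\d M_t ,
\]
and the right-hand side has mean zero.

Since $[M]_T$ is $\cF_T$-measurable, Lemma~\ref{lm:split} gives
\[
\E\big[(M_T-R)[M]_T\big]=0,\qquad \E\big[(M_T-R)^3\big]=0 .
\]
Combining these three facts, we obtain
\[
2\,\E\Lambda^3=3\,\E\big[R\,([M]_T-M_T^2)\big]+3\,\E[R^2M_T]-\E R^3 .
\]
Now $R$ is $\cG_\tau$-measurable, so optional stopping yields
\begin{align}\label{eq:key}
2\,\E\Lambda^3=3\,\E\big[R\,([M]_\tau-M_\tau^2)\big]+3\,\E[R^2M_\tau]-\E R^3 .
\end{align}

Put $z=\|\Lambda\|_3$ and $r=L^{1/3}\|R\|_3$. The sum defining $[M]_\tau$ has at most $L$ terms, so H\"older's inequality gives $[M]_\tau\le L^{1/3}\Lambda^2$. Burkholder's inequality \cite{Burkholder} states that $\|M_\tau\|_p\le(p-1)\|[M]_\tau^{1/2}\|_p$ for $p\ge2$. Thus
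\[
\|[M]_\tau\|_{3/2}\le L^{1/3}z^2,\qquad\|M_\tau\|_3\le2L^{1/6}z .
\]
Applying H\"older's inequality to \eqref{eq:key} and using $L\ge1$, we get
\[
2z^3\le15rz^2+6r^2z+r^3 .
\]
Since $\frac{15}{8}+\frac{6}{64}+\frac1{512}<2$, this forces $z\le8r$.
\end{proof}

\subsection{From third moments to second moments}

To bound a variance, we need an $L^2$ version of Lemma~\ref{lm:third}. We obtain it by a stopping-time decomposition of the kind used for martingale extrapolation \cite{BG}.

\begin{lemma}\label{lm:second}
Under the hypotheses of Lemma~\ref{lm:third},
\[
\|\Lambda\|_2\le300\,L^{1/3}\|S\|_2 .
\]
\end{lemma}
\begin{proof}
Let $S_t=(\int_0^tb_s^2\,\d s)^{1/2}$. For $j\in\mathbb Z$, define the source
\[
b^{(j)}_t=b_t\1\{2^j\le S_t<2^{j+1}\},
\]
and denote the associated quantities by $R_j$, $\psi^{(j)}$ and $\Lambda_j$. We have $b_t=\sum_jb_t^{(j)}$ for almost every $t$. Linearity and \eqref{eq:gronwall} give $\psi=\sum_j\psi^{(j)}$. Since $b^{(j)}$ vanishes when $S<2^j$, Minkowski's inequality gives
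\begin{align}\label{eq:mink}
\Lambda\le\sum_{j:\,2^j\le S}\Lambda_j .
\end{align}

The source $b^{(j)}$ vanishes before the stopping time $\alpha_j=T\wedge\inf\{t:S_t\ge2^j\}$, and its $L^2(\d t)$ norm is at most $2^{j+1}$. Moreover, $\{S\ge2^j\}\in\cF_{\alpha_j}$. Lemma~\ref{lm:R} in the Appendix therefore gives $\E|R_j|^3\le(14\cdot2^j)^3\,\PP(S\ge2^j)$. By Lemma~\ref{lm:third},
\begin{align}\label{eq:piece}
\E\Lambda_j^3\le112^3\,L\,8^j\,\PP(S\ge2^j).
\end{align}

H\"older's inequality and \eqref{eq:mink} give
\[
\Lambda^3\le\Big(\sum_{j:\,2^j\le S}2^{j/2}\Big)^2\sum_j2^{-j}\Lambda_j^3
\le12\,S\sum_j2^{-j}\Lambda_j^3 .
\]
With the convention $0/0=0$, it follows from \eqref{eq:piece} that
\[
\E[\Lambda^3/S]\le12\cdot112^3L\sum_j4^j\,\PP(S\ge2^j)\le16\cdot112^3L\,\E S^2 .
\]
Finally, $\E\Lambda^2\le(\E[\Lambda^3/S])^{2/3}(\E S^2)^{1/3}$, and $16^{1/3}\cdot112<300$.
\end{proof}

\subsection{The variance revealed by one cluster}

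\begin{proof}[Proof of Theorem~\ref{thm:one}]
Reversing all spins while keeping $\omega$ fixed preserves the Edwards--Sokal law. Hence both sides of the inequality are sums of the contributions of the even and odd parts of $f$, and we may treat these parts separately.

Suppose that $f$ is odd. Then $f(\sigma^{C_u})=-f(\sigma^{V\setminus C_u})$. Given $(C_u,\sigma_u)$, the configurations $\sigma$ and $\sigma^{V\setminus C_u}$ have the same law. Thus $\E[f|C_u,\sigma_u]=\E[\delta_uf|C_u,\sigma_u]$, and Jensen's inequality proves the claim with constant $1$.

Now suppose that $f$ is even. Conditioning on $\sigma_u=1$ changes neither side, so we may use the exploration. Write
\[
\delta\deq\delta_uf=\tfrac12\big(f(\sigma)-f(\sigma^{V\setminus C_u})\big),
\qquad
D_t\deq\frac{\ave{f;\sigma_{y_t}}_{t-}}{1+m_t}.
\]
By Proposition~\ref{prop:filter}, $\E[f|C_u]=\ave{f}_T=\E f+\int D_t\,\d\widetilde N_t$. Therefore
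\begin{align}\label{eq:var}
\Var\big[\E[f|C_u]\big]=\E\int D_t^2(1+m_t)\,\d t .
\end{align}

For $k\ge0$, let $\tau_k$ be the first time at which $|C(t)|=2^k$, with $\tau_k=T$ if there is no such time. Fix $k$ and a sign $\pm$, and set
\[
b_t=D_t^\pm\,\1\{\tau_k<t\le\tau_{k+1}\},\qquad
A_k^\pm=\E\int b_t^2(1+m_t)\,\d t .
\]
The quantities $A_k^\pm$ sum to \eqref{eq:var}, and $\E S^2\le A_k^\pm$. The source $b$ satisfies the hypotheses of Lemma~\ref{lm:second} with $\tau=\tau_{k+1}$ and $L=2^{k+1}$.

Conditioning on $\cF_t$ inside the integral defining $R$ gives
\[
\E[fR]=\E\int b_tD_t(1+m_t)\,\d t=\pm A_k^\pm .
\]
On the other hand, $\E[fM_T]=0$, because $f(\sigma)$ is $\cG_0$-measurable. Also, reversing the spins outside $C_u$ preserves their law given $\cF_T$ and changes the sign of $B$. Hence
\[
\E[fR]=\E[fB]=\E[\delta B].
\]

Let $H_k=\{|C_u|\ge2^k\}$ and $w_k=(2^k|C_u|)^{1/2}$. Outside $H_k$, the source vanishes, and so do $R$, $M$ and $B$. By the Cauchy--Schwarz inequality,
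\begin{align}\label{eq:CS}
A_k^\pm\le\big(\E[w_k\1_{H_k}\delta^2]\big)^{1/2}\,\big\|B/\sqrt{w_k}\big\|_2 .
\end{align}

We bound the two terms of $B=R-M_T$ separately. Since $w_k\ge1$, Lemma~\ref{lm:R} gives $\|R/\sqrt{w_k}\|_2\le3\|S\|_2$. For the other term, note that $T=\tau_{l+1}$ on $\{|C_u|<2^{l+1}\}$, and that
\[
\E M_{\tau_{l+1}}^2=\E[M]_{\tau_{l+1}}\le2^{(l+1)/3}\,\E\Lambda^2 .
\]
Splitting according to the events $\{2^l\le|C_u|<2^{l+1}\}$ and using Lemma~\ref{lm:second}, we obtain
\begin{align*}
\E\big[M_T^2/w_k\big]
&\le\sum_{l\ge k}2^{-(k+l)/2}\,2^{(l+1)/3}\cdot300^2\,2^{2(k+1)/3}\,\E S^2\\
&=2\cdot300^2\,\E S^2\sum_{i\ge0}2^{-i/6}
\ \le\ 1.8\cdot10^6\,\E S^2 .
\end{align*}
Thus $\|B/\sqrt{w_k}\|_2^2\le2\cdot10^6A_k^\pm$. Substituting this into \eqref{eq:CS} gives
\[
A_k^\pm\le2\cdot10^6\,\E[w_k\1_{H_k}\delta^2].
\]
Finally, $\sum_{k\ge0}w_k\1_{H_k}\le4|C_u|$. Summing over $k$ and both signs bounds \eqref{eq:var} by $1.6\cdot10^7\,\E[|C_u|\delta^2]$.
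\end{proof}

\section{Connections with strong data processing inequalities}\label{sec:SDPI}

\subsection{The spectral gap of the Wolff algorithm}

Let $K$ be the channel that takes $\sigma$, chooses a uniform vertex $U$, samples its cluster, and outputs
\[
Y=\big(U,\ C_U,\ (\sigma_v)_{v\notin C_U}\big).
\]
Composing $K$ with its backward channel gives a reversible, positive semidefinite kernel $W$, which flips $C_U$ with probability $1/2$. Wolff's original algorithm always flips $C_U$, and its kernel is $2W-I$. The Dirichlet form of $W$ is
\[
\cE_W(f,f)=\E\big[\Var[f(\sigma)|Y]\big]=\frac1n\sum_{u\in V}\E\big[(\delta_uf)^2\big].
\]
Its spectral gap is $\gap(W)=\inf_f\cE_W(f,f)/\Var[f]$, and its relaxation time is $1/\gap(W)$.

\begin{theorem}\label{thm:gap}
For every Ising ferromagnet on $n$ vertices in zero field,
\[
\frac1{\kappa n}\le\gap(W)\le\frac{\chi_*}{n},
\qquad\text{where }\ \chi_*\deq\min_{v\in V}\sum_{u\in V}\E[\sigma_u\sigma_v].
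\]
\end{theorem}
\begin{proof}
The lower bound is Theorem~\ref{thm:main}. For the upper bound, take $f(\sigma)=\sigma_v$. Then $\Var[f]=1$, and Proposition~\ref{prop:markov} gives $\E[(\delta_uf)^2]=\PP(v\in C_u)=\E[\sigma_u\sigma_v]$.
\end{proof}

\begin{example}[Optimality at every temperature]
On a path with all couplings equal to $\beta$, we have $\E[\sigma_u\sigma_v]=(\tanh\beta)^{|u-v|}$, so $\chi_*\le e^{2\beta}$. Hence, for each fixed $\beta\ge0$, the largest relaxation time of $W$ among connected $n$-vertex graphs is $\Theta(n)$. More generally, the relaxation time is $\Theta(n)$ along any sequence of models with bounded susceptibility.
\end{example}

\begin{remark}
The restriction to two spin values is essential. For Potts models with $q\ge3$, the Swendsen--Wang gap can be superpolynomially small \cite{GoreJerrum}. Recoloring one cluster has a smaller Dirichlet form than recoloring all clusters, so the analogue of Theorem~\ref{thm:gap} fails. In our proof, the symmetry of $B$ is lost. \hfill$\diamond$
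\end{remark}

\subsection{Power divergences}

For $1<p\le2$, let $\Phi_p(t)=t^p$. The case $p=2$ generates the $\chi^2$-divergence.

\begin{theorem}\label{thm:SDPI}
For every Ising ferromagnet on $n$ vertices in zero field and every $1<p\le2$,
\[
\eta_{\Phi_p}(\mu,W)\le\eta_{\Phi_p}(\mu,K)\le1-\frac{p(p-1)}{2\kappa n}.
\]
\end{theorem}
\begin{proof}
The first inequality is ordinary data processing. For the second, let $f\ge0$. Jensen's inequality gives $\E f^{p/2}\le(\E f)^{p/2}$, so $\Ent_{\Phi_p}[f]\le\Var[f^{p/2}]$. Given $Y$, the input is uniform on two configurations. Theorem~\ref{thm:main} and Lemma~\ref{lm:twopoint} therefore give
\[
\Ent_{\Phi_p}[f]\le\kappa n\,\E\big[\Var[f^{p/2}|Y]\big]
\le\frac{2\kappa n}{p(p-1)}\,\E\big[\Ent_{\Phi_p}[f|Y]\big].
\]
Now apply \eqref{eq:eta}.
\end{proof}

\section{Some applications}\label{sec:apps}

\subsection{Monte Carlo error and mixing}

\begin{corollary}\label{cor:mix}
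Let $(X_i)$ be Wolff's original chain, started from $\mu$. For every $f$ and every integer $t\ge1$,
\[
\Var\Big[\frac1t\sum_{i=1}^tf(X_i)\Big]\le\frac{\kappa n}{t}\Var_\mu[f].
\]
Moreover, $\chi^2(\nu W^t\|\mu)\le e^{-2t/(\kappa n)}\chi^2(\nu\|\mu)$ for every initial law $\nu$.
\end{corollary}
\begin{proof}
On functions of mean zero, the eigenvalues $\lambda$ of $2W-I$ lie in $[-1,1-2/(\kappa n)]$. The quantity $t^{-1}\sum_{i,j=1}^t\lambda^{|i-j|}$ is at most $1$ for $\lambda\le0$ and at most $2/(1-\lambda)$ for $\lambda>0$. Expanding $f-\E f$ in eigenfunctions proves the first bound. The second holds because the corresponding eigenvalues of $W$ lie in $[0,1-1/(\kappa n)]$.
\end{proof}

Thus $W$ mixes in $O(n)$ steps from any initial law with bounded $\chi^2$-divergence from $\mu$. From an arbitrary state, it mixes in $O(n\log(1/\mu_*))$ steps, where $\mu_*=\min_\sigma\mu(\sigma)$.

\subsection{External fields}

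Consider an Ising ferromagnet with fields $h_v\ge0$. Add a vertex $0$ with couplings $J_{0v}=h_v$. Under the enlarged zero-field measure, $(\sigma_0\sigma_v)_{v\in V}$ has the desired law. The kernel $W$ induces a chain on these variables, in which flipping a cluster that contains $0$ amounts to flipping its complement. This is the lazy version of the ghost-spin algorithm of \cite{KDS}.

\begin{corollary}
This chain has spectral gap at least $1/(\kappa(n+1))$ for all nonnegative couplings and fields.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to even functions on the enlarged vertex set.
\end{proof}

\subsection{$O(N)$ models}

For $N\ge2$, let the unit vectors $s_x\in\mathbb R^N$ have joint density proportional to $\exp(\sum_{xy}J_{xy}\,s_x\cdot s_y)$. Draw an independent uniform unit vector $r$. Let $Z$ record $r$, the numbers $|r\cdot s_x|$, and the components of the $s_x$ orthogonal to $r$. Given $Z$, the signs of $r\cdot s_x$ form a zero-field Ising ferromagnet with couplings $J_{xy}|r\cdot s_x||r\cdot s_y|$.

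The lazy Wolff algorithm applies one step of $W$ to these signs. The \emph{idealized embedding algorithm} of \cite{CEPS} resamples all of them from their conditional law. Let $\cE$ and $\cE_{\rm id}$ be the respective Dirichlet forms.

\begin{corollary}
For all nonnegative couplings and every square-integrable $f$,
\[
\frac1{\kappa n}\,\cE_{\rm id}(f,f)\le\cE(f,f)\le\cE_{\rm id}(f,f).
\]
\end{corollary}
\begin{proof}
We have $\cE_{\rm id}(f,f)=\E[\Var[f|Z]]$ and $\cE(f,f)=\E[\Var[f|Z,Y]]$. The upper bound follows from the law of total variance. For the lower bound, apply Theorem~\ref{thm:main} conditionally on $Z$, using the fact that $\kappa$ does not depend on the couplings.
\end{proof}

\section{Summary of contributions and concluding remarks}\label{sec:summary}

The results above hold for every graph and all ferromagnetic couplings.
\begin{itemize}
\item The Efron--Stein--Steele inequality holds with a universal constant when clusters replace single spins (Theorem~\ref{thm:main}).
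\item The Wolff algorithm has relaxation time $O(n)$, and this worst-case order is attained at every fixed temperature (Theorem~\ref{thm:gap}).
\item The associated channel contracts each power divergence of order $1<p\le2$ by a factor $1-\Omega((p-1)/n)$ (Theorem~\ref{thm:SDPI}).
\end{itemize}
These bounds count cluster updates, and one update may inspect every edge. They also do not cover the relative entropy, since the estimate in Theorem~\ref{thm:SDPI} degenerates as $p\searrow1$. A modified log-Sobolev inequality with constant $\Omega(1/n)$ would improve the worst-case mixing bound after Corollary~\ref{cor:mix} to $O(n\log n)$ for polynomially bounded couplings. We have not proved such an inequality. Nor do we know whether Theorem~\ref{thm:main} holds with $\kappa=1$, as it does for independent spins.

\appendix
\section{Miscellaneous lemmas}

\begin{lemma}\label{lm:R}
Every source satisfies $\|R\|_2\le3\|S\|_2$. If the source vanishes before a stopping time $\alpha$, and $S\le s$ for a constant $s>0$, then $\E[|R|^3\,|\,\cF_\alpha]\le(7s)^3$.
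\end{lemma}
\begin{proof}
By \eqref{eq:two}, $R=\int b\,\d\widetilde N-\int b\,\d\widehat N$. Both intensities are at most $2$, so each integral has second moment at most $2\,\E S^2$. This proves the first claim.

For $\lambda\in\mathbb R$, let $\theta_t=\lambda b_t\1\{|\lambda b_t|\le1/2\}$, and put $\phi(x)=e^x-1-x$. The variables
\begin{align*}
Z_1&=\exp\Big(\int2\theta_t\,\d\widetilde N_t-\int\phi(2\theta_t)(1+m_t)\,\d t\Big),\\
Z_2&=\exp\Big(-\int2\theta_t\,\d\widehat N_t-\int\phi(-2\theta_t)(1+\sigma_{y_t})\,\d t\Big)
\end{align*}
are terminal values of bounded exponential martingales for $(\cF_t)$ and $(\cG_t)$, respectively. Both martingales equal $1$ at time $\alpha$ almost surely. Hence $\E[\sqrt{Z_1Z_2}\,|\,\cF_\alpha]\le1$.

Since $\phi(x)\le x^2$ for $|x|\le1$,
\[
\sqrt{Z_1Z_2}\ge\exp\Big(\int\theta_t(\sigma_{y_t}-m_t)\,\d t-8\int\theta_t^2\,\d t\Big).
\]
When $|\lambda b_t|>1/2$, we have $|\lambda b_t(\sigma_{y_t}-m_t)|\le4\lambda^2b_t^2$. It follows that $e^{\lambda R-8\lambda^2S^2}\le\sqrt{Z_1Z_2}$, and so $\E[e^{\lambda R}|\cF_\alpha]\le e^{8\lambda^2s^2}$. Take $\lambda=\pm1/(4s)$ and use $|x|^3\le27e^{-3}(e^x+e^{-x})$ to get
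\[
\E[|R|^3\,|\,\cF_\alpha]\le(4s)^3\cdot54\,e^{-5/2}\le(7s)^3 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:twopoint}
If $U$ takes two nonnegative values with probability $1/2$ each, and $1<p\le2$, then
\[
\Ent_{\Phi_p}[U]\ge\tfrac12p(p-1)\Var[U^{p/2}].
\]
\end{lemma}
\begin{proof}
By homogeneity, we may assume that the values are $1\pm x$ with $0\le x\le1$. Taylor's formula and the convexity of $t\mapsto t^{p-2}$ give
\[
\Ent_{\Phi_p}[U]=p(p-1)\int_0^x(x-t)\,\frac{(1+t)^{p-2}+(1-t)^{p-2}}2\,\d t\ge\tfrac12p(p-1)x^2 .
\]
Both values of $U^{p/2}$ lie in $[1-x,1+x]$, so $\Var[U^{p/2}]\le x^2$.
\end{proof}

\end{document}
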